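\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\pit}{\pi^{(2)}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\Rev}{Rev}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Inf}{Inf}

\title{\bf Near-critical percolation in three dimensions:\\ The scaling relations}
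\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Below six dimensions, the critical exponents of Bernoulli percolation are predicted to satisfy scaling and hyperscaling relations that leave only two of them free. Kesten proved these relations in two dimensions using planar topology. In this paper we prove the three-dimensional analogue of Kesten's theorem. Writing $\pi$ and $\pit$ for the one-arm and two-arm probabilities of critical bond percolation on $\Z^3$, we show that the correlation length $\xi$, the susceptibility $\chi$ and the infinite cluster density $\theta$ satisfy
\[
|p-p_c|\,\xi(p)^3\,\pit(\xi(p))\asymp 1,\qquad \chi(p)\asymp \xi(p)^3\pi(\xi(p))^2,\qquad\text{and}\qquad \theta(p)\asymp\pi(\xi(p)),
\]
the first two on both sides of $p_c$ and the third for $p>p_c$. These estimates do not assume that any exponent exists. They imply that if two of $\beta,\gamma,\nu$ exist then so do $\beta,\gamma,\delta,\eta,\nu$ and $\Delta$, with the same values on both sides of $p_c$, and that
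\[
\gamma=(2-\eta)\nu=\beta(\delta-1),\qquad \Delta=\beta\delta,\qquad\text{and}\qquad 3\nu=\gamma+2\beta .
\]
We take as inputs the estimates of Guo, Li and Zeng at $p_c$ and the path comparison inequality of Feng. The main new step is a way of separating and gluing pairs of distinct clusters without planarity.
\end{abstract}

\tableofcontents

\section{Introduction}

\textbf{Scaling theory below the upper critical dimension.}
Bernoulli bond percolation on $\Z^d$ is expected to be described by power laws at and near its critical point. Let $K$ be the cluster of the origin. The infinite cluster density $\theta$, the susceptibility $\chi$ and the correlation length $\xi$ should satisfy
\[
\theta(p)\approx(p-p_c)^{\beta},\quad \chi(p)\approx|p-p_c|^{-\gamma},\quad \xi(p)\approx|p-p_c|^{-\nu},\quad
\frac{\E_p[|K|^{k+1};|K|<\infty]}{\E_p[|K|^{k};|K|<\infty]}\approx|p-p_c|^{-\Delta},
\]
and the critical model should satisfy $\P_{p_c}(|K|\geq n)\approx n^{-1/\delta}$ and $\P_{p_c}(0\lr x)\approx|x|^{-d+2-\eta}$. Here $\approx$ means that the ratio of the logarithms tends to one. The exponents $\gamma$, $\nu$ and $\Delta$ should not depend on the side from which $p_c$ is approached. In every dimension one expects the \textbf{scaling relations}
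\begin{equation}\label{eq:scaling}
\gamma=(2-\eta)\nu=\beta(\delta-1)\qquad\text{and}\qquad\Delta=\beta\delta,
\end{equation}
and for $d\leq 6$ one also expects the \textbf{hyperscaling relation}
\begin{equation}\label{eq:hyperscaling}
d\nu=\gamma+2\beta .
\end{equation}
See \cite[Chapter 9]{Grimmett}. In three dimensions no exact values are conjectured for the individual exponents, so these relations are the main exact predictions about them.

For $d=2$ the relations are a theorem of Kesten \cite{Kesten}; see also \cite{Nolin,DCM}. It is through this theorem that conformal invariance yields the values of $\beta$, $\gamma$ and $\nu$ on the triangular lattice \cite{SW}. In high dimensions the lace expansion \cite{HS,FvdH} shows that the model is mean-field, and \eqref{eq:hyperscaling} fails. In intermediate dimensions there are one-sided inequalities \cite{Tasaki} and results conditional on postulates about near-critical behaviour \cite{BCKS}.

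For \emph{long-range} percolation, Hutchcroft \cite{H1,H2,H3} has developed a non-perturbative theory above, below and at the upper critical dimension. It includes the subcritical relation $\gamma=(2-\eta)\nu$ when the model is effectively long-range. The method differentiates with respect to the density of \emph{long} edges, whose effect on a cluster is governed by its volume. It does not reach the effectively short-range low-dimensional regime, and dimensions $3$, $4$ and $5$ are singled out in \cite{H3} as a major challenge. In that regime one must understand \emph{short} pivotal edges, whose two clusters interact strongly on every scale.

The nearest-neighbour model \emph{at} $p_c$ has recently become much more accessible. Kozma and Nitzan \cite{KN} reduced the conjecture $\theta(p_c)=0$ to a correlation inequality, which has since been proved \cite{Leder,OpenAI}; see also \cite{WY}. Feng \cite{Feng} found an inequality comparing a conditioned cluster with a fixed path, and deduced polynomial decay of the one-arm probability. Guo, Li and Zeng \cite{GLZ} then established the relations between the one-arm probability, the two-point function and the volume tail at $p_c$ on $\Z^3$.

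\medskip

The goal of this paper is to prove the remaining, \emph{near-critical} part of the theory on $\Z^3$, namely the relations \eqref{eq:scaling} and \eqref{eq:hyperscaling}, on both sides of the critical point and in an up-to-constants form.

\subsection{Definition of the model and statement of main results}

Let $d\geq3$ and let $\P_p$ be the law of nearest-neighbour Bernoulli bond percolation on $\Z^d$. We write $|x|$ for the $\ell^\infty$ norm, and use it to measure all distances and diameters. For real $r\geq0$ we set $B_r(x)=\{y:|y-x|\leq r\}$ and $\partial B_r(x)=\{y:|y-x|=\lfloor r\rfloor\}$, omitting $x$ when it is the origin. The set of edges with both endpoints in $U$ is $E(U)$. The event ``$X\lr Y$ in $U$'' means that an open path with all its vertices in $U$ joins $X$ to $Y$. We define
\[
\pi_p(r)=\P_p(0\lr\partial B_r)\qquad\text{and}\qquad W_p(r,R)=\P_p(B_r\lr\partial B_R),
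\]
with $W_p(r,R)=1$ when $R\leq r$.

Write each edge as $e=\{e^-,e^+\}$, with $e^+-e^-$ one of the basis vectors $\mathbf e_1,\ldots,\mathbf e_d$. For $r\geq1$, the \textbf{two-arm event} $\mathcal A(e,r)$ occurs if, in the configuration restricted to $E(B_r(e^-))\setminus\{e\}$, the endpoints of $e$ lie in distinct clusters that both meet $\partial B_r(e^-)$. For $r<1$ it is the sure event. We set
\[
\pit_p(r)=\P_p(\mathcal A(e,r))\qquad\text{and}\qquad N_p(r)=r^d\,\pit_p(r),
\]
and drop the subscript $p$ when $p=p_c$. One should think of $N(r)$ as the number of pivotal edges on scale $r$. The \textbf{characteristic length} is
\[
L(p)=\min\{r\in\mathbb N:|p-p_c|\,N(r)\geq1\}.
\]
Finally, we write $\rad(K)=\sup_{x\in K}|x|$ and $\tau^f_p(x)=\P_p(0\lr x,\,|K|<\infty)$, and, as in \cite{Kesten}, we define
\[
\theta(p)=\P_p(|K|=\infty),\qquad\chi(p)=\sum_x\tau^f_p(x),\qquad\text{and}\qquad\xi(p)^2=\frac1{\chi(p)}\sum_x|x|^2\tau_p^f(x).
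\]

\noindent\textbf{Asymptotic notation.}
All parameters $p$ lie in $[p_c/2,(1+p_c)/2]$. We write $f\preceq g$ if $f\leq Cg$ for a constant $C$ depending only on $d$, and $f\asymp g$ if $f\preceq g\preceq f$. Any further dependence is shown by a subscript. The positive constants $c$ and $C$ may change from line to line.

\medskip\noindent\textbf{The input at criticality.}
We say that \textbf{(Crit)} holds if there are constants $0<\kappa\leq a<1$ and $M_0<\infty$ such that
\begin{equation}\label{eq:crit1}
\Bigl(\frac rR\Bigr)^{a}\preceq\frac{\pi(R)}{\pi(r)}\asymp W(r,R)\preceq\Bigl(\frac rR\Bigr)^{\kappa}\qquad\text{for all }1\leq r\leq R
\end{equation}
and
\begin{equation}\label{eq:crit2}
\P_{p_c}(0\lr x\text{ in }B_{M_0n})\succeq\pi(n)^2\qquad\text{for all $n\geq 1$ and }n\leq|x|\leq2n.
\end{equation}

\begin{theorem}[Guo, Li and Zeng {\cite[Theorem 1.1]{GLZ}}]\label{thm:GLZ}
If $d=3$ then \emph{(Crit)} holds.
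\end{theorem}

The proof in \cite{GLZ} uses an annulus estimate from a companion paper of the same authors, listed there as in preparation. Our three-dimensional conclusions inherit this dependence. To keep it visible, we prove our theorems under (Crit) in any dimension $d\geq3$.

\medskip\noindent\textbf{Main results.}
Our first theorem expresses the near-critical quantities in terms of the two critical arm probabilities.

\begin{theorem}[Scaling relations]\label{thm:main}
Suppose that $d=3$, or more generally that \emph{(Crit)} holds. For all $p\neq p_c$ in a neighbourhood of $p_c$ and all integers $k\geq1$,
\[
\xi(p)\asymp L(p),\qquad |p-p_c|\,\xi(p)^d\,\pit(\xi(p))\asymp1,\qquad\text{and}\qquad
\E_p\bigl[|K|^k;|K|<\infty\bigr]\asymp_k\xi(p)^{dk}\pi(\xi(p))^{k+1}.
\]
If $p>p_c$ then also $\theta(p)\asymp\pi(\xi(p))$.
\end{theorem}

Since $L(p)$ depends only on $|p-p_c|$, it follows that for small $t>0$
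\begin{equation}\label{eq:exponent_free}
\xi(p_c+t)\asymp\xi(p_c-t)\qquad\text{and}\qquad\chi(p_c+t)\asymp\chi(p_c-t)\asymp\xi(p_c-t)^d\,\theta(p_c+t)^2 .
\end{equation}
The last estimate is \eqref{eq:hyperscaling} in a form that makes no reference to exponents.

\begin{corollary}\label{cor:exponents}
Let $d=3$ and suppose that two of $\beta$, $\gamma$ and $\nu$ exist, where for $\gamma$ and $\nu$ either side of $p_c$ may be used. Then $\beta,\gamma,\delta,\eta,\nu$ and $\Delta$ all exist, the values of $\gamma$, $\nu$ and $\Delta$ are the same on both sides of $p_c$, and \eqref{eq:scaling} and \eqref{eq:hyperscaling} hold. The hypothesis is equivalent to the existence of $\lambda_1$ and $\lambda_2$ with $\pi(r)\approx r^{-\lambda_1}$ and $\pit(r)\approx r^{-\lambda_2}$, and in this case
\[
\nu=\frac1{3-\lambda_2},\qquad\beta=\frac{\lambda_1}{3-\lambda_2},\qquad\gamma=\frac{3-2\lambda_1}{3-\lambda_2},\qquad\Delta=\frac{3-\lambda_1}{3-\lambda_2}.
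\]
\end{corollary}

These results follow from the fact that the model looks critical below the scale $L(p)$ and off-critical above it.

\begin{theorem}[Near-critical connection probabilities]\label{thm:connections}
Suppose that $d=3$, or more generally that \emph{(Crit)} holds. There are positive constants $c$ and $C$ such that the following hold for all $p\neq p_c$ in a neighbourhood of $p_c$.
\begin{enumerate}
\item If $r,|x|\leq cL(p)$ then $\pi_p(r)\asymp\pi(r)$, $\pit_p(r)\asymp\pit(r)$, and $\tau^f_p(x)\asymp\pi(|x|)^2$.
\item If $p<p_c$ then $\pi(|x|)^2e^{-C|x|/L(p)}\preceq\P_p(0\lr x)\preceq\pi(|x|)^2e^{-c|x|/L(p)}$ for all $x\in\Z^d$.
\item $\P_p(r\leq\rad(K)<\infty)\preceq\pi(r)\exp[-c(r/L(p))^c]$ for all $r\geq1$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove that any exponent exists, and we do not treat the specific heat exponent. The restriction $a<1$ in (Crit) ensures that every long path is likely to be hit by large clusters. Numerical estimates suggest that it holds for $d=4$ and fails for $d=5$.
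\end{remark}

\subsection{About the proof}

As in \cite{Kesten}, upper bounds on $p$-derivatives follow from Russo's formula and independence, and the difficulty lies in the lower bounds. One must show that a pivotal \emph{box} of radius $\rho$ accounts for about $N(\rho)$ pivotal \emph{edges}. This requires joining two distinct clusters that arrive at the box from outside to two distinct clusters that leave an edge inside it, while keeping the two resulting clusters distinct. Kesten does this with lowest crossings and dual paths. We replace these by three observations.

\begin{enumerate}
\item \emph{Separation.} We do not try to keep two clusters apart everywhere on the boundary of a box. We give each crossing cluster one boundary vertex, its \emph{tip}, chosen as a function of that cluster alone. Given the cluster, the rest of the configuration is ordinary percolation and is unlikely to come near the tip.
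\item \emph{Gluing.} Feng's proof writes the indicator of a connection event as a sum over open paths with decreasing weights. We expand four connections in this way at once. Given the four paths, the weights and the requirement that the clusters be distinct are all decreasing, so Harris's inequality lets us seal off two corridors. Inside each corridor we remove the weights at a constant cost and make the connection.
\item \emph{Regularity.} The first observation is useful only if shrinking a box by a constant factor does not make it much less likely to be pivotal. We prove this, on average over the box, by comparing pivotality with a conditional variance, which is subadditive.
\end{enumerate}

The result is Proposition~\ref{prop:comparison}, a comparison of derivatives in the spirit of Aizenman and Grimmett \cite{AG} that is sharp on every scale. We combine it with the OSSS inequality \cite{OSSS}, used as in \cite{DRT} but with boxes as variables. In Section~\ref{sec:window} this gives the width of the near-critical window; the second-derivative estimate used there plays the role of Kesten's stability theorem for the four-arm probability. In Section~\ref{sec:beyond} we integrate the same inequality for connections much longer than $L(p)$.

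\medskip

\textbf{We assume (Crit) for the rest of the paper.} We use Russo's formula, the Harris and BK inequalities, and uniqueness of the infinite cluster without further comment; see \cite{Grimmett}.

\section{Gluing and blocking in the near-critical window}

In this section we recall Feng's inequality, define the near-critical window, and prove the estimates on monotone events that hold inside it.

\subsection{Comparison with fixed paths}

In this subsection graphs are finite, and $\P$ is an arbitrary product measure on edge configurations, with parameters in $[0,1]$.

\begin{theorem}[Feng {\cite[Section 2]{Feng}}]\label{thm:Feng}
Let $X$ and $A$ be disjoint non-empty sets of vertices in a finite graph $G$. There is a finite index set $\mathcal P$ with the following properties. Each $\gamma\in\mathcal P$ has an edge set $E(\gamma)$ that contains a path from $X$ to $A$, and all of whose edges are connected to $X$ within $E(\gamma)$. It also has a decreasing function $\phi_\gamma$ of the edges outside $E(\gamma)$, with values in $(0,1]$. Writing $V(\gamma)$ for the union of $X$ and the endpoints of $E(\gamma)$, we have:
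\begin{enumerate}
\item[(i)] $\one(X\lr A)=\sum_{\gamma\in\mathcal P}\one(E(\gamma)\text{ is open})\,\phi_\gamma$.
\item[(ii)] $\phi_\gamma$ is unchanged by closing edges that are not connected to $V(\gamma)$ by an open path.
\item[(iii)] $\E[\phi_\gamma\one(T\nlr V(\gamma))]\leq\E[\phi_\gamma]\,\P(T\nlr V(\gamma))^{1/3}$ for every vertex set $T$ and every product measure.
\end{enumerate}
\end{theorem}

Here is the translation from \cite{Feng}. Contract $X$ to a vertex and apply Feng's reduction to degree three, which replaces each vertex by a path of always-open edges. Then $\mathcal P$ is the set of self-avoiding paths from the source to the target in the new graph, and $E(\gamma)$ is the set of original edges used by $\gamma$. The weight is $\phi_\gamma=2^{b-|S|}$, where $S$ is the vertex set of $\gamma$ without its last vertex and $b$ counts the clusters off $\gamma$ that meet $S$ but not the target. Item (i) is \cite[Lemma 1]{Feng}, item (ii) is clear from the formula, and item (iii) is \cite[Lemma 2 and Proposition 1]{Feng}.

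Summing (iii) over $\gamma$ gives \cite[Theorem 2]{Feng}, which states that
\begin{equation}\label{eq:Feng}
\P(X\nlr T\mid X\lr A)\leq\max_\zeta\P(X\cup\zeta\nlr T)^{1/3}.
\end{equation}
The maximum is over fixed paths $\zeta$ from $X$ to $A$, which need not be open. (The bound is trivial if $X$ meets $A$.) Since $1-(1-q)^{1/3}\geq q/3$, two applications of \eqref{eq:Feng} give
\begin{equation}\label{eq:two_sets}
\P(X\lr Y)\geq\frac19\,\P(X\lr A)\,\P(Y\lr A')\min_{\zeta,\zeta'}\P(\zeta\lr\zeta'),
\end{equation}
where $\zeta$ runs over paths from $X$ to $A$ and $\zeta'$ over paths from $Y$ to $A'$.

We also use \eqref{eq:Feng} in the following iterated form. Let $S\subseteq\Z^d$ be connected, let $U\subseteq \Z^d$ be finite, and let $A_0,\ldots,A_k$ be vertex sets with $A_0\cap S\cap U\neq\emptyset$. Suppose that $\P(\tilde S\nlr A_{i+1}\text{ in }U)\leq q$ whenever $i<k$ and $\tilde S\supseteq S$ is connected and meets $A_i\cap U$. Applying \eqref{eq:Feng} with $X=S\cap U$, $A=A_i$ and $T=A_{i+1}$ for each $i$ gives
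\begin{equation}\label{eq:chain}
\P(S\lr A_k\text{ in }U)\geq(1-q^{1/3})^k .
\end{equation}

We will need a version of (iii) in which the connection may use edges that the weight does not see.

\begin{lemma}\label{lem:supergraph}
In the setting of Theorem~\ref{thm:Feng}, let $G^+$ be a finite graph containing $G$. For every product measure on $G^+$, every vertex set $T$ of $G^+$ and every $\gamma\in\mathcal P$,
\[
\E\bigl[\phi_\gamma\one(T\lr V(\gamma)\text{ in }G^+)\bigr]\geq\frac13\,\E[\phi_\gamma]\,\P(T\lr V(\gamma)\text{ in }G^+).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:supergraph}]
By conditioning, we may assume that the edges outside $G$ are deterministic. We use downward induction on $|T|$, for all product measures on $G$ at once. We may assume that no open edge outside $G$ leaves $T$, since otherwise we can enlarge $T$. We may also assume that $T$ is disjoint from $V(\gamma)$, since otherwise the claim is trivial.

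Let $\mathcal C$ be the set of vertices connected to $T$ by open edges of $G$, including $T$ itself. By (iii),
\[
\E[\phi_\gamma\one(\mathcal C\cap V(\gamma)\neq\emptyset)]\geq\tfrac13\,\E[\phi_\gamma]\,\P(\mathcal C\cap V(\gamma)\neq\emptyset).
\]
If $\mathcal C=T$ then $T\nlr V(\gamma)$ in $G^+$. Let $T'\supsetneq T$ be a possible value of $\mathcal C$ that is disjoint from $V(\gamma)$, and let $\P'$ be obtained from $\P$ by closing all edges of $G$ that touch $T'$. By (ii) and the induction hypothesis,
\[
\E[\phi_\gamma\one(T\lr V(\gamma))\mid\mathcal C=T']=\E'[\phi_\gamma\one(T'\lr V(\gamma))]\geq\tfrac13\,\E'[\phi_\gamma]\,\P(T\lr V(\gamma)\mid\mathcal C=T'),
\]
with all connections in $G^+$. Since $\phi_\gamma$ is decreasing, $\E'[\phi_\gamma]\geq\E[\phi_\gamma]$. Summing over $T'$ completes the induction.
\end{proof}

\subsection{Stable parameters}

To avoid boundary terms in Russo's formula, we define the window using the tori $\T_m=(\Z/m\Z)^d$. Let $M\geq\max\{100,3M_0\}$ be an integer constant, to be fixed in Lemma~\ref{lem:two_point}. For integers $n\geq1$ and $n\leq|x|\leq2n$, set
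\[
g_{n,x}(p)=\P_p^{\T_{Mn}}(0\lr x).
\]
By (Crit) and the bound $g_{n,x}(p)\leq\pi_p(n/3)^2$, we have $g_{n,x}(p_c)\asymp\pi(n)^2$ with constants that do not depend on $M$. We say that $p$ is \textbf{$r$-stable} if
\[
\frac12\leq\frac{g_{n,x}(p)}{g_{n,x}(p_c)}\leq2\qquad\text{for all }n\leq r\text{ and }n\leq|x|\leq2n .
\]
The $r$-stable parameters form a closed interval containing $p_c$, which shrinks as $r$ grows.

\begin{lemma}\label{lem:two_point}
If $M$ is large enough and $p$ is $r$-stable, then $\P_p(0\lr x\text{ in }B_{Mn})\succeq\pi(n)^2$ for all $n\leq r$ and $n\leq|x|\leq2n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:two_point}]
By monotonicity we may take $p\leq p_c$. Suppose that $0$ and $x$ are connected in $\T_{Mn}$ but not in $B_{Mn/3}$. Then both have arms to distance $n/3$, and $B_{3n}$ is connected to $\partial B_{Mn/3}$. These three events are independent, so this has probability $\preceq M^{-\kappa}\pi(n)^2$. For large $M$ this is at most half of $g_{n,x}(p)$.
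\end{proof}

The second moment argument in the next proof is a two-sided version of the one in \cite[Section 2]{GLZ}.

\begin{lemma}[Connecting along a corridor]\label{lem:corridor}
Let $\ell\geq1$, and suppose that $p$ is $\ell$-stable or that $p\geq p_c$. Let $\Pi$ be a path with $|\Pi|$ edges, and let $U$ be the set of vertices within distance $\ell$ of $\Pi$. If $S$ and $S'$ are connected sets of diameter at least $\ell$ that both meet $\Pi$, then
\[
\P_p(S\lr S'\text{ in }U)\geq\exp\bigl[-C(1+|\Pi|/\ell)\bigr].
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:corridor}]
We may take $p\leq p_c$. If $\ell<8M$ it suffices to open all of $\Pi$, so assume that $n=\lfloor\ell/8M\rfloor\geq1$.

We first treat one step. Let $|z-z'|=8n$. Let $S_1$ be a connected set of diameter at least $\ell$ that meets $B_n(z)$, and let $S_2$ be a connected set that contains $z'$ and meets $\partial B_n(z')$. We claim that
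\begin{equation}\label{eq:one_step}
\P_p(S_1\lr S_2\text{ in }B_\ell(z))\succeq1.
\end{equation}
For $1\leq i\leq n$ choose $w_i\in S_1$ with $|w_i-z|=n+i$ and $w'_i\in S_2$ with $|w_i'-z'|=i$. Let $Z$ count the pairs $(i,j)$ with $w_i\lr w_j'$ in $B_\ell(z)$. Since $5n\leq|w_i-w_j'|\leq11n$, Lemma~\ref{lem:two_point} gives $\E_pZ\succeq n^2\pi(n)^2$.

Two vertices at distance $k\leq n/4$ both have arms to distance $n$ with probability at most $\pi(k/3)^2W(2k,n)\preceq\pi(k)\pi(n)$. For $k>n/4$ the probability is $\preceq\pi(n)^2$. The arms from the $w_i$ are independent of those from the $w_j'$, and we have $|w_i-w_j|,|w_i'-w_j'|\geq|i-j|$. Hence
\[
\E_pZ^2\preceq\Bigl(\sum_{i,j=1}^n\pi(|i-j|)\pi(n)\Bigr)^2\preceq n^4\pi(n)^4,
\]
where the last step uses $a<1$. Cauchy--Schwarz now gives \eqref{eq:one_step}.

Starting at a vertex $z_0\in S\cap\Pi$, walk along $\Pi$ until $S'$ is reached and then along $S'$. This produces $z_0,\ldots,z_{k-1}\in\Pi$ and $z_k\in S'$ with $|z_{i+1}-z_i|=8n$ and $k\leq1+|\Pi|/8n$. The lemma follows from \eqref{eq:one_step} and \eqref{eq:chain} with $A_i=B_n(z_i)$ for $i<k$ and $A_k=S'$.
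\end{proof}

Lemma~\ref{lem:corridor} and \eqref{eq:two_sets} imply that
\begin{equation}\label{eq:QM}
\pi_p(s')\succeq\pi(s)\,W_p(s,s')\qquad\text{for all $p\geq p_c$ and }1\leq s\leq s'.
\end{equation}
Indeed, this is trivial for $s'\leq2s$. Otherwise we work in $B_{s'}$ and take $X=\{0\}$, $A=\partial B_s$, $Y=\partial B_{s'}$ and $A'=B_s$.

\begin{lemma}[Arms and blocking]\label{lem:blocking}
Let $p$ be $r$-stable.
\begin{enumerate}
\item $W_p(s,s')\preceq\pi(s')/\pi(s)$ for all $0\leq s\leq s'\leq r$. In particular $\pi_p(s')\preceq\pi(s')$.
\item If $1\leq\ell\leq r$ and $A\geq1$, then with probability $\succeq_A1$ there is no open path of diameter at least $\ell$ in $B_{A\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:blocking}]
For $p\leq p_c$ the first item follows from (Crit). Let $p\geq p_c$, $n\leq r$ and $x=n\mathbf e_1$. Apply \eqref{eq:two_sets} with $X=\{0\}$, $A=\partial B_n$, $Y=\{x\}$ and $A'=\partial B_n(x)$, and use Lemma~\ref{lem:corridor}. This gives $\pi_p(n)^2\preceq g_{n,x}(p)\preceq\pi(n)^2$, and the first item follows from \eqref{eq:QM}.

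For the second item, if $\ell$ is bounded we close every edge of $B_{A\ell}$. Otherwise the first item gives $s\asymp\ell$ with $W_p(s,\ell/4)\leq1/2$. Cover $B_{A\ell}$ by $O_A(1)$ boxes $B_s(y)$ and apply Harris's inequality to the events $\{B_s(y)\nlr\partial B_{\ell/4}(y)\}$.
\end{proof}

\section{From pivotal boxes to pivotal edges}\label{sec:comparison}

The goal of this section is to prove Proposition~\ref{prop:comparison}. Throughout the section we work on a torus $\T_m$, and $f$ is the indicator of $\{X\lr Y\}$ for two disjoint vertex sets $X$ and $Y$.

For a set of edges $F$, let $\Piv(F)$ be the event that $f=1$ when all of $F$ is opened and $f=0$ when all of $F$ is closed. This event is increasing in $F$ and does not depend on the edges of $F$. We define the \textbf{influence} of $F$ by
\[
\Inf(F)=\E_p\bigl[\Var(f\mid\text{edges outside }F)\bigr].
\]
For a box $B$ we write $\Piv(B)$ and $\Inf(B)$ when $F=E(B)$. We have $\Inf(F)\leq\P_p(\Piv(F))$ and $\Inf(F)\leq\Var(f)\leq\P_p(X\lr Y)$. Moreover, $\Inf(F)$ is the total squared Fourier weight of $f$ on sets meeting $F$, so it is increasing and subadditive in $F$. The total influence on scale $\rho\geq1$ is
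\[
I(\rho)=\rho^{-d}\sum_{z\in\T_m}\Inf(B_\rho(z)).
\]
By subadditivity,
\begin{equation}\label{eq:subadditive}
I(A\rho)\preceq_AI(\rho)\qquad\text{for all }A\geq1 .
\end{equation}
Given $b>0$, we call $\rho$ a \textbf{$b$-doubling scale} for $p$ if $\pit_p(4\rho)\geq b\,\pit_p(\rho)$.

\begin{prop}\label{prop:comparison}
Let $\rho\geq1$ be an integer and let $m\geq50\rho$. Suppose that $p$ is $\rho$-stable, that $\rho$ is $b$-doubling for $p$, and that each of $X$ and $Y$ lies in a box of radius $\rho$. Then
\[
N_p(\rho)\,I(\rho)\preceq_b\frac{d}{dp}\P_p(X\lr Y)+N_p(\rho)\,\P_p(X\lr Y).
\]
\end{prop}

\subsection{Influences of boxes}

We begin with a converse to the bound $\Inf(B)\leq\P_p(\Piv(B))$.

\begin{lemma}\label{lem:piv_inf}
Let $p$ be $r$-stable, let $1\leq s\leq10r$ be an integer, and let $m>4s+1$. If $B_{2s}(z)$ is disjoint from $X\cup Y$ then $\P_p(\Piv(B_s(z)))\preceq\Inf(B_{2s}(z))$.
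\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:piv_inf}]
Take $z=0$. Let $\P'$ be the conditional law given the edges outside $E(B_{2s})$, and let $q=\P'(\Piv(B_s))$.

If $X\nlr Y$ off $E(B_s)$ and $B_s\nlr\partial B_{2s}$, then $X\nlr Y$. Harris's inequality and Lemma~\ref{lem:blocking} therefore give $\P'(X\nlr Y)\succeq q$.

On the other hand, $q\leq\P'(X\lr B_s)\P'(Y\lr B_s)$ by the BK inequality. Paths from $X$ and $Y$ to $B_s$ must cross $B_{2s}\setminus B_s$. By Lemma~\ref{lem:corridor}, any two such paths are connected in $B_{2s}$ with probability $\succeq1$. Thus \eqref{eq:two_sets} gives $\P'(X\lr Y)\succeq q$.

It follows that the conditional variance of $f$ is $\succeq q$, and we conclude by taking expectations.
\end{proof}

We next bound $I(\rho)$ from below in terms of
\[
\Rev_p(\rho,n)=\frac1n\sum_{k=0}^nW_p(\rho,k).
\]
Since $\kappa<1$, Lemma~\ref{lem:blocking} and (Crit) show that
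\begin{equation}\label{eq:rev}
\Rev_p(\rho,n)\preceq(\rho/n)^\kappa\qquad\text{if $p\leq p_c$ or $p$ is $n$-stable}.
\end{equation}

\begin{lemma}\label{lem:OSSS}
Let $X\subseteq B_\rho$ and $Y\subseteq B_\rho(x)$, where $n=|x|\geq10\rho$ and $m\geq10n$. For every $p$ we have $\Var(f)\preceq\Rev_p(\rho,n)\,I(\rho)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:OSSS}]
Partition the edges into $O((m/\rho)^d)$ blocks $F_i\subseteq E(B_\rho(z_i))$. Suppose that a randomised algorithm determines $f$ by querying whole blocks, and queries $F_i$ with probability $q_i$. The OSSS inequality for product spaces \cite{OSSS} states that $\Var(f)\leq\sum_iq_i\Inf(F_i)$.

Choose an integer $j\in(\rho,n/2]$ uniformly. Explore the clusters meeting $\partial B_j$, querying each block that has an edge touching them. This determines $f$, since every path from $X$ to $Y$ meets $\partial B_j$. Given $j$, the block $F_i$ is queried with probability at most $W_p(\rho,\,||z_i|-j|\wedge n)$. Hence $q_i\preceq\Rev_p(\rho,n)$. The lemma follows by averaging over all translates of the partition.
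\end{proof}

\subsection{Isolated tips}

For the rest of the section we assume that $p$ is $\rho$-stable and that $m\geq50\rho$. Let $\eps>0$ be a small constant and assume that $\ell=\lfloor\eps\rho/60\rfloor\geq1$. We use two annuli.
\begin{itemize}
\item The \emph{inner annulus} has edges $E(B_{2\rho})\setminus E(B_\rho)$, \emph{base} $\partial B_\rho$, and \emph{rim} $\partial B_{2\rho}$.
\item The \emph{outer annulus} has edges $E(B_{9\rho})\setminus E(B_{8\rho})$, base $\partial B_{9\rho}$, and rim $\partial B_{8\rho}$.
\end{itemize}
A cluster of the configuration restricted to an annulus is \emph{crossing} if it meets both the base and the rim. Its \textbf{tip} is its lexicographically first vertex on the rim. The annulus is \textbf{bad} if the tip of some crossing cluster is within distance $\eps\rho$ of a different cluster that meets the base.

\begin{lemma}\label{lem:tips}
Each of the two annuli is bad with probability $\preceq\eps^\kappa$.
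\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tips}]
By Lemma~\ref{lem:blocking}, the probability that a crossing cluster exists is bounded away from one. By the BK inequality, the expected number of crossing clusters is therefore bounded. Condition on a given subgraph being a crossing cluster. The edges not touching it still have their product law, and its tip is at distance at least $\rho$ from the base. So the conditional probability that another cluster joins the base to the $\eps\rho$-neighbourhood of the tip is at most $W_p(\eps\rho,\rho)\preceq\eps^\kappa$. Summing over subgraphs gives the claim.
\end{proof}

Suppose now that $X\cup Y$ is disjoint from $B_{20\rho}$, and let $e=\{0,\mathbf e_1\}$. On each rim fix a set of $O_\eps(1)$ \emph{net points} such that every vertex of the rim is within distance $\ell$ of one of them. An ordered pair of net points on the same rim is \emph{admissible} if they are at distance at least $50\ell$.

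Given admissible pairs $(u,v)$ on the inner rim and $(u',v')$ on the outer rim, define four graphs, each with a source and a target, as follows. Each graph is induced by its vertex set, with $e$ removed, and each target is intersected with the vertex set.
\[
\begin{array}{c|c|c|c}
\text{graph}&\text{vertex set}&\text{source}&\text{target}\\\hline
G_1&B_{2\rho}\setminus B_{50\ell}(v)&e^-&B_\ell(u)\\
G_2&\T_m\setminus(B_{8\rho-1}\cup B_{50\ell}(v'))&X&B_\ell(u')\\
G_3&B_{2\rho}\setminus B_{50\ell}(u)&e^+&B_\ell(v)\\
G_4&\T_m\setminus(B_{8\rho-1}\cup B_{50\ell}(u'))&Y&B_\ell(v')
\end{array}
\]
Let $\mathcal E_i$ be the event that the source is connected to the target in $G_i$. Let $\mathcal D_{\rm in}$ be the event that $e^-\nlr e^+$ in $E(B_{4\rho})\setminus\{e\}$, and let $\mathcal D_{\rm out}$ be the event that $X\nlr Y$ off $E(B_{5\rho})$. We set
\[
\mathsf{In}(u,v)=\mathcal E_1\cap\mathcal E_3\cap\mathcal D_{\rm in}\qquad\text{and}\qquad\mathsf{Out}(u',v')=\mathcal E_2\cap\mathcal E_4\cap\mathcal D_{\rm out}.
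\]

\begin{lemma}\label{lem:in_out}
If $\mathcal A(e,4\rho)$ occurs and the inner annulus is not bad, then $\mathsf{In}(u,v)$ occurs for some admissible pair. If $\Piv(B_{5\rho})$ occurs and the outer annulus is not bad, then $\mathsf{Out}(u',v')$ occurs for some admissible pair.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:in_out}]
In the first case, the clusters of $e^-$ and $e^+$ in $E(B_{2\rho})\setminus\{e\}$ are disjoint, and each contains a crossing cluster of the inner annulus. Each of their vertices in the annulus lies in a cluster of the annulus that meets the base. Hence each of the two clusters is at distance more than $\eps\rho\geq60\ell$ from a tip belonging to the other. Take $u$ and $v$ to be net points within distance $\ell$ of these two tips.

The second case is the same, using the sets of vertices connected to $X$ and to $Y$ off $E(B_{8\rho})$.
\end{proof}

\subsection{Inserting a pivotal edge}

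The next lemma is the core of the paper.

\begin{lemma}\label{lem:insertion}
For all admissible pairs, $\P_p(\Piv(\{e\}))\succeq_\eps\P_p(\mathsf{In}(u,v))\,\P_p(\mathsf{Out}(u',v'))$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:insertion}]
None of these events depends on $e$, so we take $e$ to be closed. We call $G_1,G_2$ \emph{red} and $G_3,G_4$ \emph{blue}.

\medskip\noindent\emph{Step 1: Corridors.}
Choose paths $\Pi_{\rm r}$ from $u$ to $u'$ and $\Pi_{\rm b}$ from $v$ to $v'$ in $B_{8\rho}\setminus B_{2\rho-1}$, each of length $O(\rho)$, such that
\begin{itemize}
\item they are at distance more than $5\ell$ from each other;
\item each is at distance more than $3\ell$ from both graphs of the other colour.
\end{itemize}
To do this, let the paths follow rays from the origin between radii $2\rho$ and $3\rho$ and between radii $7\rho$ and $8\rho$. In the remaining shell, route one around the other, which is possible since $d\geq3$ and $\eps$ is small.

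Let $U_{\rm r}$ and $U_{\rm b}$ be the $2\ell$-neighbourhoods of the two paths. Each is at distance more than $\ell$ from the other and from the graphs of the other colour. We call the edges of $E(U_{\rm r})\cup E(U_{\rm b})$ \emph{corridor edges}.

\medskip\noindent\emph{Step 2: Expansion over paths.}
Apply Theorem~\ref{thm:Feng} in each $G_i$. For a tuple $\gamma=(\gamma_1,\ldots,\gamma_4)$, write $\phi_i=\phi_{\gamma_i}$, $V_i=V(\gamma_i)$ and $\Phi=\phi_1\phi_2\phi_3\phi_4$. Call the edges of $\bigcup_iE(\gamma_i)$ \emph{path edges}. Let $w(\gamma)$ be the probability that they are all open, and let $\P^\gamma$ be the product measure obtained by conditioning on this event. The events $\mathsf{In}$ and $\mathsf{Out}$ are independent, so item (i) gives
\begin{align*}
\P_p(\mathsf{In}(u,v))\,\P_p(\mathsf{Out}(u',v'))&=\sum_\gamma w(\gamma)\,\E^\gamma[\Phi\,\one(\mathcal D_{\rm in}\cap\mathcal D_{\rm out})],\\
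\P_p(\Piv(\{e\}))&\geq\sum_\gamma w(\gamma)\,\E^\gamma[\Phi\,\one(\Piv(\{e\}))].
\end{align*}
It suffices to compare these sums term by term. Fix $\gamma$.

\medskip\noindent\emph{Step 3: Sealing the corridors.}
Let $\mathcal B$ be the event that no open path in $B_{9\rho}$ of diameter at least $\ell$ avoids all path edges and all corridor edges. Let $\mathcal D$ be the event that $\mathcal D_{\rm in}\cap\mathcal D_{\rm out}$ holds after closing all corridor edges that are not path edges. Both events are decreasing, and under $\P^\gamma$ they are determined by the edges outside the corridors. Since $\Phi$ is decreasing, Harris's inequality and Lemma~\ref{lem:blocking} give
\begin{equation}\label{eq:sealing}
\E^\gamma[\Phi\,\one(\mathcal B\cap\mathcal D)]\succeq_\eps\E^\gamma[\Phi\,\one(\mathcal D)]\geq\E^\gamma[\Phi\,\one(\mathcal D_{\rm in}\cap\mathcal D_{\rm out})].
\end{equation}

We claim that on $\mathcal B\cap\mathcal D$ the red set $V_1\cup V_2$ is not connected to the blue set $V_3\cup V_4$, whatever the states of the corridor edges. The two sets are disjoint on $\mathcal D$. Suppose that $\zeta$ is a shortest open path from the red set to the blue set, so that $\zeta$ uses no path edges.

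If $\zeta$ meets $U_{\rm r}$, follow it from its last visit to $U_{\rm r}$ until it is at distance $\ell$ from $U_{\rm r}$. This happens before it reaches $U_{\rm b}$ or the blue set, so the resulting segment contradicts $\mathcal B$. By the same argument run backwards, $\zeta$ does not meet $U_{\rm b}$. Thus $\zeta$ uses no corridor edges.

If $\zeta$ has an endpoint in $B_{2\rho}$, then $\mathcal B$ confines it to $B_{3\rho}$, so it joins $V_1$ to $V_3$ there. Otherwise it joins $V_2$ to $V_4$, and $\mathcal B$ keeps it out of $B_{5\rho}$. Both cases contradict $\mathcal D$, which proves the claim.

\medskip\noindent\emph{Step 4: Connecting inside the corridors.}
Let $\mathcal C_{\rm r}$ be the event that $V_1\lr V_2$ off $E(U_{\rm b})$, and let $\mathcal C_{\rm b}$ be the event that $V_3\lr V_4$ off $E(U_{\rm r})$. On $\mathcal B\cap\mathcal D\cap\mathcal C_{\rm r}\cap\mathcal C_{\rm b}$ we have $X\lr e^-$, $Y\lr e^+$ and $X\nlr Y$, so $e$ is pivotal.

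Let $\P'$ be the product measure obtained from $\P^\gamma$ by conditioning on all edges outside the corridors. Under $\P'$, the variable $\phi_1\phi_2\one(\mathcal C_{\rm r})$ depends only on $E(U_{\rm r})$, and $\phi_3\phi_4\one(\mathcal C_{\rm b})$ depends only on $E(U_{\rm b})$. They are therefore independent.

The graphs $G_1$ and $G_2$ have no common edges, so we can remove their weights one at a time. First condition on the edges outside $G_1$, which fixes $\phi_2$, and apply Lemma~\ref{lem:supergraph} to $\gamma_1$ with $T=V_2$. Then apply it to $\gamma_2$ with $T=V_1$. This gives
\[
\E'[\phi_1\phi_2\one(\mathcal C_{\rm r})]\geq\tfrac13\,\E'[\phi_1]\,\E'[\phi_2\one(\mathcal C_{\rm r})]\geq\tfrac19\,\E'[\phi_1\phi_2]\,\P'(\mathcal C_{\rm r}).
\]
The sets $V_1$ and $V_2$ contain paths of diameter at least $\ell$ that end within distance $\ell$ of $u$ and $u'$. Extending $\Pi_{\rm r}$ to these two endpoints and applying Lemma~\ref{lem:corridor}, we get
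\[
\P'(\mathcal C_{\rm r})\geq\P_p(V_1\lr V_2\text{ in }U_{\rm r})\succeq_\eps1.
\]
The same holds for blue, so $\E'[\Phi\one(\mathcal C_{\rm r}\cap\mathcal C_{\rm b})]\succeq_\eps\E'[\Phi]$. Multiplying by $\one(\mathcal B\cap\mathcal D)$ and taking expectations gives
\[
\E^\gamma[\Phi\,\one(\Piv(\{e\}))]\succeq_\eps\E^\gamma[\Phi\,\one(\mathcal B\cap\mathcal D)].
\]
Together with \eqref{eq:sealing}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comparison}]
Write $P(p)=\P_p(X\lr Y)$. We will choose $\eps$ depending only on $b$. If $\rho<60/\eps$, then subadditivity and Russo's formula give $I(\rho)\preceq\sum_e\Inf(\{e\})\leq P'(p)$, which suffices. So assume that $\rho\geq60/\eps$.

The event $\mathcal A(e,4\rho)$ is contained in $\mathcal A(e,\rho)$, which is independent of the inner annulus. By Lemmas~\ref{lem:tips} and~\ref{lem:in_out},
\[
\sum_{(u,v)}\P_p(\mathsf{In}(u,v))\geq\pit_p(4\rho)-C\eps^\kappa\pit_p(\rho)\geq\frac b2\,\pit_p(\rho)
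\]
when $\eps$ is small. Hence some admissible pair has $\P_p(\mathsf{In}(u,v))\succeq_{b,\eps}\pit_p(\rho)$.

Similarly, $\Piv(B_{5\rho})$ is contained in $\Piv(B_{9\rho})$, which is independent of the outer annulus. Let $z$ be any vertex such that $B_{20\rho}(z)$ is disjoint from $X\cup Y$, and let $e_z=\{z,z+\mathbf e_1\}$. Applying Lemmas~\ref{lem:tips}--\ref{lem:insertion} centred at $z$ gives
\[
\Inf(B_\rho(z))\leq\P_p(\Piv(B_{5\rho}(z)))\leq C\eps^\kappa\,\P_p(\Piv(B_{9\rho}(z)))+C_{b,\eps}\frac{\P_p(\Piv(\{e_z\}))}{\pit_p(\rho)}.
\]
By Lemma~\ref{lem:piv_inf}, the first term on the right is $\preceq\eps^\kappa\Inf(B_{18\rho}(z))$. Each of the remaining $O(\rho^d)$ vertices $z$ has $\Inf(B_\rho(z))\leq P(p)$. Summing over $z$ and using \eqref{eq:subadditive} and Russo's formula, we obtain
\[
I(\rho)\leq C\,P(p)+C\eps^\kappa I(\rho)+C_{b,\eps}\frac{P'(p)}{N_p(\rho)} .
\]
Since $C$ does not depend on $\eps$, the middle term can be absorbed into the left-hand side.
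\end{proof}

\begin{corollary}\label{cor:master}
For each $b>0$ there is $c_b>0$ such that the following holds. Let $p$ be $\rho$-stable and let $\rho$ be $b$-doubling for $p$. Let $X\subseteq B_\rho$ and $Y\subseteq B_\rho(x)$ be non-empty, with $n=|x|$ and $m\geq10n$. If $\Rev_p(\rho,n)\leq c_b$ then
\[
\frac d{dp}\log\P_p^{\T_m}(X\lr Y)\geq\frac{c_b\,N_p(\rho)}{\Rev_p(\rho,n)} .
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:master}]
If $c_b\leq1/10$, the hypothesis forces $n\geq10\rho$ and
\[
\P_p(X\lr Y)\leq W_p(\rho,n/2)\leq2\Rev_p(\rho,n)\leq1/2.
\]
Lemma~\ref{lem:OSSS} then gives $I(\rho)\succeq\P_p(X\lr Y)/\Rev_p(\rho,n)$. When $c_b$ is small, this dominates the last term in Proposition~\ref{prop:comparison}.
\end{proof}

\section{The width of the window}\label{sec:window}

In this section we prove the following proposition.

\begin{prop}\label{prop:window}
We have $(R/r)^\kappa\preceq N(R)/N(r)\leq(R/r)^d$ for all $1\leq r\leq R$. Moreover, there are constants $c_1,b>0$ such that if $\rho\geq1$ is an integer and $|p-p_c|\,N(\rho)\leq c_1$, then $p$ is $3\rho$-stable, $\rho$ is $b$-doubling for $p$, and $N_p(\rho)\asymp N(\rho)$.
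\end{prop}

We call $s$ \emph{dyadic} if $s\in\{1,2,4,\ldots\}$, and write
\[
\Sigma_p(n)=\sum_{s\leq n\text{ dyadic}}N_p(s).
\]
We will often use that $N_p(1)\asymp1$, and that $N_p(s')\leq(s'/s)^dN_p(s)$ for $s\leq s'$ since $\pit_p$ is decreasing.

\subsection{The first derivative}

Let $p$ be $n$-stable, let $n\leq|x|\leq2n$, and work on $\T_{Mn}$. For each edge $e$ define
\[
\sigma(e)=\min\{|e^-|,\,|e^--x|,\,n\}\qquad\text{and}\qquad Q(e)=E(B_{\sigma(e)/10}(e^-))\cup\{e\}.
\]
We first note that for any two edges $e$ and $e'$,
\begin{equation}\label{eq:holes}
\P_p\bigl(0\lr x\text{ after opening }Q(e)\cup Q(e')\bigr)\preceq\pi(n)^2 .
\end{equation}
Indeed, the vertices of $Q(e)$ have norms in $[0.9|e^-|-1,\,1.1|e^-|+1]$, and similarly for $e'$. Removing these two intervals from $[0,n/3]$ leaves at most three intervals. The corresponding annuli around $0$ must each be crossed, and the same is true around $x$. These crossings are independent. Their probabilities are bounded by Lemma~\ref{lem:blocking}, and the product telescopes to $O(\pi(n)^2)$, because $\pi$ changes by a bounded factor across each removed interval.

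\begin{lemma}\label{lem:first}
If $p$ is $n$-stable and $n\leq|x|\leq2n$, then $g_{n,x}'(p)\preceq\Sigma_p(n)\,g_{n,x}(p)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:first}]
If $e$ is pivotal, then $\mathcal A(e,\sigma(e)/10)$ occurs, and so does the event in \eqref{eq:holes} with $e'=e$. These two events are independent. There are $O(s^d)$ edges with $\sigma(e)\leq s$ for each $s\geq 1$, so
\begin{equation}\label{eq:edge_sum}
\sum_e\pit_p(\eps\sigma(e))\preceq_\eps\Sigma_p(n)\qquad\text{for each }0<\eps\leq1.
\end{equation}
The lemma follows from Russo's formula and the estimate $g_{n,x}(p)\asymp\pi(n)^2$.
\end{proof}

Comparing this upper bound with Corollary~\ref{cor:master} shows that $N_p$ grows at least polynomially.

\begin{lemma}\label{lem:growth}
There is a constant $0<\eps_0<1$ such that if $p$ is $r$-stable and $\eps_0r\geq1$, then
\[
\Sigma_p(r)\preceq N_p(\eps_0r)\qquad\text{and}\qquad(s'/s)^\kappa N_p(s)\preceq N_p(s')\quad\text{for all }1\leq s\leq s'\leq\eps_0r .
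\]
In particular, there is a constant $b>0$ such that every $\rho\leq\eps_0r/4$ is $b$-doubling for $p$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Let $n\leq r$ be dyadic. We claim that
\begin{equation}\label{eq:record}
(n/s)^\kappa N_p(s)\preceq\Sigma_p(n)\qqu\text{for all dyadic }s\leq n .
\end{equation}
It suffices to treat the value of $s$ that maximises the left-hand side. Let $\rho=\max\{s/4,1\}$, so that $N_p(s)\leq4^dN_p(\rho)$. If $s\geq4$, then maximality gives $N_p(\rho)\leq N_p(4\rho)$, so $\rho$ is $4^{-d}$-doubling. If $s<4$, then $\rho=1$ is doubling with a fixed constant.

If $n/\rho$ is bounded then \eqref{eq:record} is trivial. Otherwise we apply \eqref{eq:rev} and Corollary~\ref{cor:master} on $\T_{Mn}$ with $X=\{0\}$ and $Y=\{x\}$, where $x=n\mathbf e_1$. This gives $(\log g_{n,x})'(p)\succeq(n/\rho)^\kappa N_p(\rho)$, and \eqref{eq:record} follows from Lemma~\ref{lem:first}.

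By \eqref{eq:record}, there is a constant $\eps=2^{-j}$ such that the scales $s\leq\eps n$ contribute at most half of $\Sigma_p(n)$. Hence $\Sigma_p(n)\preceq N_p(\eps n)$ whenever $\eps n\geq1$. Substituting this into \eqref{eq:record} with $n=s'/\eps$ proves the second estimate for dyadic $s\leq s'\leq\eps r$. Both estimates now follow with $\eps_0=\eps/2$ by rounding to dyadic scales.
\end{proof}

\subsection{The second derivative}

\begin{lemma}\label{lem:second}
Let $r$ be a sufficiently large integer and let $g=g_{r,x}$ with $x=r\mathbf e_1$. If $p$ is $r$-stable then
\[
g'(p)\asymp\Sigma_p(r)\,\pi(r)^2\qquad\text{and}\qquad|g''(p)|\preceq\Sigma_p(r)^2\,\pi(r)^2 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
The upper bound on $g'$ is Lemma~\ref{lem:first}. For the lower bound, apply Corollary~\ref{cor:master} with $\rho$ a small constant multiple of $r$. This scale is $b$-doubling and satisfies $N_p(\rho)\succeq\Sigma_p(r)$, by Lemma~\ref{lem:growth}.

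Let $f=\one(0\lr x)$, and let $D_ef$ be the difference between its values with $e$ open and with $e$ closed. Then
\[
|g''(p)|\leq\sum_{e\neq e'}\P_p(D_eD_{e'}f\neq0).
\]
If $D_eD_{e'}f\neq0$, then $\Piv(\{e,e'\})$ occurs, and each of the two edges is pivotal for some state of the other. By symmetry we may assume that $\sigma(e)\geq\sigma(e')$. Let $h=\max\{1,|e^--e'^-|\}$ and $\eps_1=\eps_0/10$.

\medskip\noindent\emph{Pairs with $h\geq\eps_1\sigma(e)$.}
The events $\mathcal A(e,\eps_1\sigma(e)/10)$ and $\mathcal A(e',\eps_1\sigma(e')/10)$ both occur, as does the event in \eqref{eq:holes}. These three events depend on disjoint sets of edges. By \eqref{eq:edge_sum}, such pairs contribute $\preceq\Sigma_p(r)^2\pi(r)^2$.

\medskip\noindent\emph{Pairs with $h<\eps_1\sigma(e)$.}
Let $s$ be dyadic with $s/2<h\leq s$. Then $s\leq\eps_0r/4$, and $B_{4s}(e^-)$ contains neither $0$ nor $x$. The three independent events $\mathcal A(e,h/3)$, $\mathcal A(e',h/3)$ and $\Piv(B_{2s}(e^-))$ all occur. For each $e$ there are $O(s^d)$ choices of $e'$. By Lemma~\ref{lem:piv_inf}, \eqref{eq:subadditive} and Lemma~\ref{lem:growth}, the pairs with a given $s$ contribute at most a constant multiple of
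\[
s^d\,\pit_p(s/6)^2\sum_z\Inf(B_{4s}(z))\preceq N_p(s)^2I(s).
\]
Since $s$ is $b$-doubling, Proposition~\ref{prop:comparison} gives
\[
N_p(s)^2I(s)\preceq N_p(s)\bigl(g'(p)+N_p(s)g(p)\bigr)\preceq N_p(s)\,\Sigma_p(r)\,\pi(r)^2 .
\]
Summing over $s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
The first claim follows from Lemma~\ref{lem:growth}, since $p_c$ is $r$-stable for every $r$.

Let $J_r$ be the interval of $r$-stable parameters. We claim that
\begin{equation}\label{eq:Sigma_stable}
\Sigma_p(r)\asymp\Sigma_{p_c}(r)\qquad\text{for all }p\in J_r .
\end{equation}
This is trivial for bounded $r$. Otherwise let $G=g/\pi(r)^2$, with $g$ as in Lemma~\ref{lem:second}. That lemma gives $|(\log G')'|\preceq G'$ on $J_r$. Since $G$ is bounded on $J_r$, integration shows that $\log G'$ varies by $O(1)$ over $J_r$. This proves \eqref{eq:Sigma_stable}.

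Let $p$ be an endpoint of $J_r$. Either $p$ is an endpoint of $[p_c/2,(1+p_c)/2]$, or some $g_{n,x}$ with $n\leq r$ changes by a factor of $2$ between $p_c$ and $p$. In both cases $|p-p_c|\,\Sigma_{p_c}(r)\succeq1$, using Lemma~\ref{lem:first} and \eqref{eq:Sigma_stable} in the second case.

Now take $r=\lceil4\rho/\eps_0\rceil$. By Lemma~\ref{lem:growth}, for every $p\in J_r$ the scale $\rho$ is $b$-doubling and $\Sigma_p(r)\asymp N_p(\rho)$. Hence $J_r$ contains every $p$ with $|p-p_c|N(\rho)\leq c_1$ for a suitable constant $c_1$, and \eqref{eq:Sigma_stable} gives $N_p(\rho)\asymp N(\rho)$.
\end{proof}

\section{Beyond the window}\label{sec:beyond}

Throughout this section $t>0$ is small and $\rho$ is the largest integer with $tN(\rho)\leq c_1$. By Proposition~\ref{prop:window},
\begin{equation}\label{eq:rho}
tN(\rho)\asymp1\qquad\text{and}\qquad\rho\asymp L(p_c\pm t).
\end{equation}
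Corollary~\ref{cor:master} applies at scale $\rho$ to every $q\in[p_c-t,p_c+t]$. So there is a constant $c_2>0$ such that, for all such $q$, all $x$ with $|x|=n$, and all $m\geq10n$,
\begin{equation}\label{eq:master}
\frac d{dq}\log\P_q^{\T_m}(B_\rho\lr B_\rho(x))\geq\frac{c_2}{t\Rev_q(\rho,n)}\qquad\text{whenever }\Rev_q(\rho,n)\leq c_2 .
\end{equation}
We transfer estimates to $\Z^d$ using the inequality $\P_q(X\lr Y)\leq\liminf_{m\to\infty}\P_q^{\T_m}(X\lr Y)$.

\subsection{The subcritical phase}

\begin{prop}\label{prop:subcritical}
If $p=p_c-t$ then $\pi_p(n)\preceq\pi(\rho)e^{-cn/\rho}$ for all $n\geq\rho$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:subcritical}]
Integrate \eqref{eq:master} over $[p,p_c]$ using \eqref{eq:rev}. This gives
\[
\P_p(B_\rho\lr B_\rho(x))\leq\exp[-c(|x|/\rho)^\kappa]\qquad\text{for }|x|\geq C\rho.
\]
Let $R=A\rho$ for an integer $A$, and cover $\partial B_R$ by $k=O(A^{d-1})$ boxes of radius $\rho$ centred on $\partial B_R$. If $A$ is a large enough constant, then $kW_p(\rho,R)\leq k^2e^{-cA^\kappa}\leq1/e$. Splitting a path at its first visit to $\partial B_R$ and using the BK inequality, we get
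\[
W_p(\rho,n+R)\leq k\,W_p(\rho,R)\,W_p(\rho,n)\leq e^{-1}W_p(\rho,n).
\]
Thus $W_p(\rho,n)\preceq e^{-cn/\rho}$, and we conclude using $\pi_p(n)\leq\pi(\rho)W_p(\rho,n)$.
\end{proof}

\subsection{The density of the infinite cluster}

\begin{prop}\label{prop:theta}
If $p=p_c+t$ then $\P_p(B_\rho\lr\infty)\succeq1$ and $\theta(p)\asymp\pi(\rho)$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:theta}]
Write $\Theta(q)=\P_q(B_\rho\lr\infty)$, which is positive for $q>p_c$. For the first claim we may assume that $\Theta(p)<c_2$.

Let $p_c<q_1<q_2\leq p$. For $q\leq q_2$ we have $\Rev_q(\rho,n)\leq\Rev_{q_2}(\rho,n)$, and the right-hand side tends to $\Theta(q_2)$ as $n\to\infty$. At the two endpoints we have
\[
\P_{q_2}^{\T_m}(B_\rho\lr B_\rho(x))\leq W_{q_2}(\rho,n/3)^2\qquad\text{and}\qquad\P_{q_1}(B_\rho\lr B_\rho(x))\geq\Theta(q_1)^2,
\]
the latter by Harris's inequality and uniqueness of the infinite cluster. We integrate \eqref{eq:master} over $[q_1,q_2]$ and let $m\to\infty$ and then $n\to\infty$, which gives
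\[
q_2-q_1\leq\frac{2t}{c_2}\,\Theta(q_2)\log\frac{\Theta(q_2)}{\Theta(q_1)} .
\]
For $k\geq0$, the set of $q\in(p_c,p]$ with $2^{-k-1}<\Theta(q)/\Theta(p)\leq2^{-k}$ is therefore an interval of length $\preceq t\,2^{-k}\Theta(p)$. These intervals cover $(p_c,p]$, so $t\preceq t\,\Theta(p)$, which is the first claim.

Taking $s=\rho$ and $s'\to\infty$ in \eqref{eq:QM} gives $\theta(p)\succeq\pi(\rho)\Theta(p)\succeq\pi(\rho)$. Lemma~\ref{lem:blocking} gives $\theta(p)\leq\pi_p(\rho)\preceq\pi(\rho)$.
\end{proof}

\subsection{Finite clusters in the supercritical phase}

In this subsection $p=p_c+t$. We prove the following.

\begin{prop}\label{prop:finite}
We have $\P_p(n\leq\rad(K)<\infty)\preceq\pi(\rho)\exp[-c(n/\rho)^c]$ for all $n\geq\rho$.
\end{prop}

For integers $k\geq1$ we define
\[
u(k)=\sup\P_p\bigl(S\nlr B_k(z')\text{ in }B_{4k}(z)\bigr),
\]
where the supremum is over connected sets $S$ of diameter at least $k$, vertices $z\in S$, and vertices $z'$ with $|z'-z|\leq2k$.

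Suppose that $S$ is connected with diameter at least $k$, that $\Pi$ is a path from $S$ to a vertex $z'$, and that $U$ is the $5k$-neighbourhood of $\Pi$. Applying \eqref{eq:chain} to boxes of radius $k$ centred at every $k$th vertex of $\Pi$ and at $z'$ gives
\begin{equation}\label{eq:u_chain}
\P_p(S\nlr B_k(z')\text{ in }U)\leq(1+|\Pi|/k)\,u(k)^{1/3}.
\end{equation}

The proof of the next lemma steers connections using the square-root trick and lattice symmetries, as in \cite{GM,KN,Feng}.

\begin{lemma}\label{lem:seed}
For each $\eps>0$ there is an integer $k$ with $\rho\leq k\preceq_\eps\rho$ and $u(k)\leq\eps$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:seed}]
Let $\Lambda$ be a large integer. We write $o(1)$ for quantities that tend to zero as $\Lambda\to\infty$, uniformly in $t$. By independence and Proposition~\ref{prop:theta},
\[
\prod_{j\geq0}W_p(\Lambda^j\rho,\Lambda^{j+1}\rho)\geq\P_p(B_\rho\lr\infty)\succeq1.
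\]
So there is an integer $s$ with $\rho\leq s\preceq_\Lambda\rho$ and $W_p(s,\Lambda s)\geq1-1/\Lambda$. Let $R=\Lambda s$ and $h=R/4d$, and cover $\partial B_R$ by $O(1)$ boxes $B_h(y)$ with $|y|=R$. By Harris's inequality, one of these satisfies
\[
\P_p(B_s\nlr B_h(y)\text{ in }B_R)=o(1).
\]
The same then holds for every $y$ in the orbit $\mathcal Y$ of this vertex under signed permutations of the coordinates.

We claim that if $S$ is connected with diameter at least $R$, then
\begin{equation}\label{eq:steer}
\P_p(S\nlr B_h(z+y)\text{ in }B_R(z))=o(1)\qquad\text{for all }z\in S\text{ and }y\in\mathcal Y.
\end{equation}
Apply \eqref{eq:Feng} in $B_R(z)$ with source $B_h(z+y)$, with $A=B_s(z)$ and with $T=S$. Any path $\zeta$ from the source to $A$ crosses each of the disjoint annuli $\{v:w\leq|v-z|\leq3w\}$ with $w=4^is\leq R/6$, and so does $S$. Join $\zeta$ to $S$ by a path in $\partial B_{2w}(z)$ of length $O(w)$. By Lemma~\ref{lem:corridor}, $\zeta$ and $S$ are connected within each annulus with probability $\succeq1$. There are $\succeq\log\Lambda$ annuli, so \eqref{eq:steer} follows.

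Let $k=2R$, and let $S,z,z'$ be as in the definition of $u(k)$. Each vector $\pm2R\mathbf e_i$ is a sum of two elements of $\mathcal Y$. Hence there are $z_0=z,z_1,\ldots,z_j\in B_{5R}(z)$ with increments in $\mathcal Y$ such that $j\leq4d$ and $|z_j-z'|\leq R$. We apply \eqref{eq:chain} and \eqref{eq:steer} with $A_i=B_{ih}(z_i)$ and $U=B_{4k}(z)$. Since $A_j\subseteq B_k(z')$, this gives $u(k)=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
We use a rescaling argument of the type introduced in \cite{ACCFR}. Let $D$ be a large constant divisible by $24$, and let $S,z,z'$ be as in the definition of $u(Dk)$. For $1\leq i\leq6$ choose a vertex of $S$ at distance $iDk/24$ from $z$. If $D$ is large enough, these six vertices can be joined to $B_{Dk/2}(z')$ by paths in $B_{3Dk}(z)$ that have length $O(Dk)$ and are at distance more than $10k$ from each other. The $5k$-neighbourhoods of these paths are disjoint, so \eqref{eq:u_chain} and independence give
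\[
u(Dk)\leq C_0\,u(k)^2
\]
for a constant $C_0\geq1$. By Lemma~\ref{lem:seed} there is $k_0\asymp\rho$ with $k_0\geq\rho$ and $C_0u(k_0)\leq1/e$. Writing $k_j=D^jk_0$, we deduce that $u(k_j)\leq\exp(-2^j)$.

By \eqref{eq:u_chain}, any path $\zeta$ from $0$ to $\partial B_{k_j}$ satisfies $\P_p(\zeta\nlr\partial B_{k_{j+1}})\preceq u(k_j)^{1/3}$. It follows from \eqref{eq:Feng} that
\[
\P_p(k_j\leq\rad(K)<k_{j+1})\preceq\pi_p(k_j)\,u(k_j)^{1/9}\preceq\pi(\rho)\exp(-2^j/9).
\]
Summing over $j$ proves the claim for $n\geq k_0$. For $\rho\leq n<k_0$ it follows from $\pi_p(\rho)\preceq\pi(\rho)$.
\end{proof}

\subsection{Proofs of the main theorems}

Let $p=p_c\pm t$. By \eqref{eq:rho} and \eqref{eq:crit1}, we may work with $\rho$ in place of $L(p)$.

\begin{proof}[Proof of Theorem~\ref{thm:connections}]
The two-arm estimate follows from Proposition~\ref{prop:window}. Since $p$ is $3\rho$-stable, Lemma~\ref{lem:blocking} gives $\pi_p(r)\preceq\pi(r)$ for $r\leq\rho$. For integers $r\leq\rho$, Lemma~\ref{lem:two_point} gives
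\[
\pi_p(r)^2\geq\P_p(0\lr3r\mathbf e_1)\succeq\pi(r)^2.
\]
For every $x$ we therefore have
\begin{equation}\label{eq:tau_upper}
\P_p(0\lr x)\leq\pi_p(|x|/3)^2\preceq\pi(|x|\wedge\rho)^2 .
\end{equation}
If $1\leq n=|x|\leq\rho$, then the events $\{0\lr x\text{ in }B_{Mn}\}$ and $\{B_{Mn}\nlr\partial B_{2Mn}\}$ are independent. Lemmas~\ref{lem:two_point} and~\ref{lem:blocking} then give
\begin{equation}\label{eq:tau_lower}
\tau_p^f(x)\succeq\pi(|x|)^2\qquad\text{for }|x|\leq\rho.
\end{equation}
This proves item 1.

Item 3 and the upper bound in item 2 follow from Propositions~\ref{prop:subcritical} and~\ref{prop:finite}. Here we use that $\pi(\rho)\preceq(r/\rho)\pi(r)$ for $r\geq\rho$, and absorb the factor $r/\rho$ into the exponential.

For the lower bound in item 2 with $|x|>\rho$, apply \eqref{eq:two_sets} in a large box with $X=\{0\}$, $A=\partial B_\rho$, $Y=\{x\}$ and $A'=\partial B_\rho(x)$. By Lemma~\ref{lem:corridor} with $\ell=\rho$, this gives $\P_p(0\lr x)\succeq\pi(\rho)^2e^{-C|x|/\rho}$.
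\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use Hutchcroft's universal tightness theorem \cite[Theorem 2.2]{Htight}. Let $B\ni0$ be a finite set, and let $\mu$ be the least integer such that the probability that some cluster has at least $\mu$ vertices in $B$ is at most $1/e$. The theorem states that
\[
\P_p(|K\cap B|\geq\alpha\mu)\leq e^{1-\alpha/9}\,\P_p(|K\cap B|\geq\mu)\qquad\text{for all }\alpha\geq1,
\]
so that $\E_p|K\cap B|^j\preceq_j\mu^{j-1}\E_p|K\cap B|$. The definition of $\mu$ also gives $\mu^2\preceq\sum_{x,y\in B}\P_p(x\lr y)$. Taking $B=B_{2R}$ and using \eqref{eq:tau_upper}, we obtain
\[
\E_p|K\cap B_{2R}|^j\preceq_jR^{dj}\,\pi(R\wedge\rho)^{j+1}.
\]
We split according to the dyadic scale of $\rad(K)$, and apply Cauchy--Schwarz and item 3 of Theorem~\ref{thm:connections}. For integers $k\geq1$ and $i\geq0$ this gives
\begin{align*}
\E_p\bigl[|K|^k\rad(K)^i;|K|<\infty\bigr]&\preceq_{k,i}1+\sum_{R\text{ dyadic}}R^i\,\bigl(\E_p|K\cap B_{2R}|^{2k}\bigr)^{1/2}\,\P_p(R\leq\rad(K)<\infty)^{1/2}\\
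&\preceq_{k,i}\sum_{R\text{ dyadic}}R^{i+dk}\,\pi(R\wedge\rho)^{k+1}e^{-c(R/\rho)^c}\preceq_{k,i}\rho^{i+dk}\pi(\rho)^{k+1},
\end{align*}
where the last step uses \eqref{eq:crit1} and $dk>(k+1)a$.

For the lower bounds, let $Z=|K\cap(B_\rho\setminus B_{\rho/2})|\,\one(|K|<\infty)$. We have $\E_pZ\succeq\rho^d\pi(\rho)^2$ by \eqref{eq:tau_lower}, and $\P_p(Z>0)\preceq\pi(\rho)$. H\"older's inequality then gives
\[
\E_p[|K|^k;|K|<\infty]\geq\frac{(\E_pZ)^k}{\P_p(Z>0)^{k-1}}\succeq_k\rho^{dk}\pi(\rho)^{k+1}.
\]
In particular $\chi(p)\asymp\rho^d\pi(\rho)^2$. The sum $\sum_x|x|^2\tau^f_p(x)$ is at least $(\rho/2)^2\E_pZ$ and at most $\E_p[|K|\rad(K)^2;|K|<\infty]$, so $\xi(p)\asymp\rho$. The theorem now follows from \eqref{eq:rho} and Propositions~\ref{prop:window} and~\ref{prop:theta}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exponents}]
By \eqref{eq:exponent_free}, the existence of two of $\beta,\gamma,\nu$ implies the existence of all three, on both sides of $p_c$. By Proposition~\ref{prop:window}, $\xi(p)$ is bounded above and below by positive powers of $|p-p_c|^{-1}$, and every large $r$ is comparable to $\xi(p_c+1/N(r))$. Theorem~\ref{thm:main} therefore shows that $\nu$ and $\beta$ exist if and only if $\lambda_2$ and $\lambda_1$ do, and gives the four displayed formulas.

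At criticality we have $\P_{p_c}(0\lr x)\asymp\pi(|x|)^2$ and $\P_{p_c}(|K|\geq r^3\pi(r))\asymp\pi(r)$ by \cite[Theorems 1.1 and 1.2]{GLZ}. Hence $\eta=2\lambda_1-1$ and $\delta=3/\lambda_1-1$. The relations \eqref{eq:scaling} and \eqref{eq:hyperscaling} follow by substitution.
\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{ACCFR} M.~Aizenman, J.~T. Chayes, L.~Chayes, J.~Fr\"ohlich, and L.~Russo. On a sharp transition from area law to perimeter law in a system of random surfaces. \emph{Comm. Math. Phys.} 92:19--69, 1983.

\bibitem{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63:817--835, 1991.

\bibitem{BCKS} C.~Borgs, J.~T. Chayes, H.~Kesten, and J.~Spencer. The birth of the infinite cluster: finite-size scaling in percolation. \emph{Comm. Math. Phys.} 224:153--204, 2001.

\bibitem{DCM} H.~Duminil-Copin and I.~Manolescu. Planar random-cluster model: scaling relations. \emph{Forum Math. Pi} 10:e23, 2022.

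\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi, and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189:75--99, 2019.

\bibitem{Feng} Y.~Feng. Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher. arXiv:2612.24674.

\bibitem{FvdH} R.~Fitzner and R.~van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22, no.~43, 2017.

\bibitem{Grimmett} G.~Grimmett. \emph{Percolation}. Second edition, Springer, 1999.

\bibitem{GM} G.~Grimmett and J.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430:439--457, 1990.

\bibitem{GLZ} H.~Guo, X.~Li, and Y.~Zeng. Quasi-multiplicativity and scaling relations in three-dimensional critical percolation. arXiv:2612.50439.

\bibitem{HS} T.~Hara and G.~Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.} 128:333--391, 1990.

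\bibitem{Htight} T.~Hutchcroft. Power-law bounds for critical long-range percolation below the upper-critical dimension. \emph{Probab. Theory Related Fields} 181:533--570, 2021.

\bibitem{H1} T.~Hutchcroft. Critical long-range percolation I: High effective dimension. arXiv:2508.18807.

\bibitem{H2} T.~Hutchcroft. Critical long-range percolation II: Low effective dimension. arXiv:2508.18808.

\bibitem{H3} T.~Hutchcroft. Critical long-range percolation III: The upper critical dimension. arXiv:2508.18809.

\bibitem{Kesten} H.~Kesten. Scaling relations for 2D-percolation. \emph{Comm. Math. Phys.} 109:109--156, 1987.

\bibitem{KN} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

\bibitem{Leder} J.~Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$ in all dimensions $d\geq2$. Lean 4 formalization, 2026.

\bibitem{Nolin} P.~Nolin. Near-critical percolation in two dimensions. \emph{Electron. J. Probab.} 13:1562--1623, 2008.

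\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm, and R.~Servedio. Every decision tree has an influential variable. In \emph{46th IEEE Symposium on Foundations of Computer Science}, 31--39, 2005.

\bibitem{OpenAI} OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, 2026.

\bibitem{SW} S.~Smirnov and W.~Werner. Critical exponents for two-dimensional percolation. \emph{Math. Res. Lett.} 8:729--744, 2001.

\bibitem{Tasaki} H.~Tasaki. Hyperscaling inequalities for percolation. \emph{Comm. Math. Phys.} 113:49--65, 1987.

\bibitem{WY} W.~Wu and S.~Yang. A new proof for $\theta(p_c)=0$. arXiv:2612.32129.

\end{thebibliography}

\end{document}
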